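# Optimal mixing of the switch chain and applications to generating random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The switch chain is the standard Markov chain for sampling graphs with given degrees, but the known bounds on its mixing time are polynomials of large degree. We show that it mixes in $O(m\log m)$ steps for every degree sequence with $m$ edges and maximum degree at most $c\sqrt m$. For $d$-regular graphs this gives $O(nd\log n)$ up to a linear value of $d$, and the case of fixed $d$ confirms a conjecture of Cooper, Dyer and Greenhill. The result extends to $r$-uniform hypergraphs. The proof uses switchings to compare conditional edge probabilities under the uniform measure with those under an arbitrary measure.

As an application, we show that the Steger–Wormald algorithm generates an asymptotically uniform $d$-regular graph for all $d\le n/(\log n)^{O(1)}$. This was previously known for $d\le n^{1/2-\gamma}$.

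## 1. Introduction

### 1.1. The switch chain

A simple way to randomise a graph while keeping its degrees is to pick two edges $ab,xy$ at random, replace them by $ax,by$ if the result is simple, and repeat. Kannan, Tetali and Vempala [15] studied this *switch chain* for bipartite graphs. Cooper, Dyer and Greenhill [3] proved that on $d$-regular graphs of order $n$ it mixes in $O(d^{24}n^9\log n)$ steps. For irregular sequences with $m$ edges and maximum degree $3\le\Delta\le\sqrt{2m}/3$, Greenhill and Sfragara [13] obtained $O(\Delta^{14}m^{10}\log m)$. Polynomial bounds are also known for much wider classes of sequences (see e.g. [6]).

The true mixing time has long been expected to be far smaller. The conjecture of Cooper, Dyer and Greenhill [3] (see also [24, 25]) is that

$$\text{for fixed }d,\text{ the switch chain on }d\text{-regular graphs mixes in }O(n\log n)\text{ steps.}\tag{1.1}$$

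The closest results are due to Tikhomirov and Youssef and concern regular *bipartite* graphs. They determined the order of the spectral gap when $d$ is at most a small power of $n$ [24], and proved the bipartite analogue of (1.1) [25]. To our knowledge, (1.1) itself was open, and no mixing bound of the right order was known for growing degrees.

We prove (1.1) in a more general form (see Theorem 3.3): *for $r$-uniform hypergraphs with $m$ edges and any degree sequence satisfying $\Delta^r\le cm^{r-1}$, the switch chain mixes in $O(m\log m)$ steps.* Here $c>0$ is a small constant, and both $c$ and the implicit constant depend only on $r$. In the regular case the bound is $O(nd\log n)$ for all $d$ up to a constant multiple of $n^{r-1}$. It has the right order whenever $d\le n^{r-1-\gamma}$ for a fixed $\gamma>0$ (see Proposition 3.4). For earlier work on sampling hypergraphs with given degrees, see [5].

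Our starting point is the work of Espuny Díaz, Joos, Kühn and Osthus [7]. They estimate the probability of an edge in a random regular hypergraph, conditional on other edges, by showing that few switchings are obstructed. We apply this double counting to an arbitrary probability measure. The count then has an error term, which is controlled by the rate at which the switch chain reduces relative entropy.

### 1.2. Sequential generation

A second standard generator is due to Steger and Wormald [23]. Give each of $n$ vertices $d$ points. Repeatedly join a uniformly random pair of unused points, among those pairs which create no loop or multiple edge, and restart if the process gets stuck.

Steger and Wormald showed that the output is asymptotically uniform for $d=o(n^{1/28})$. Kim and Vu [16] extended this to $d\le n^{1/3-\gamma}$. Bayati, Kim and Saberi [1] reached $d\le n^{1/2-\gamma}$ in total variation distance. See [17] for a recent extension to other models, and [11] for an exact sampler when $d=o(n^{1/2})$.

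Such results are sensitive to the rule used. If one picks vertices uniformly instead of points, the output is far from uniform for every fixed $d\ge31$, as Harangi and Márton [14] recently showed. Molloy, Surya and Warnke [21] had proved this for bounded degree sequences that are not nearly regular.

We show that the output of the Steger–Wormald algorithm is within total variation distance $(d/n)^{1/2}(\log n)^{O(1)}$ of uniform (see Theorem 4.3). This leaves open only the degrees within a polylogarithmic factor of $n$.

### 1.3. Outline of the paper

In Section 2 we bound the entropy which is lost by revealing one random edge (Corollary 2.3). In Section 3 we reveal the edges one at a time and deduce the bound on the mixing time. In Section 4 we apply the resulting Poincaré inequality to the Steger–Wormald algorithm.

### 1.4. Definitions and notation

Fix $r\ge2$. Implicit constants depend only on $r$. An *$r$-graph* is a simple $r$-uniform hypergraph, which we identify with its edge set. Let $(d_v)$ be a sequence of positive integers with sum $rm$ and maximum $\Delta$. Let $\mathcal G$ be the set of $r$-graphs with these degrees. We always assume that $\mathcal G\ne\varnothing$.

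A *switching* of $G\in\mathcal G$ is an $r\times r$ array of distinct vertices whose rows are edges of $G$ and whose columns are not. Applying it replaces the rows by the columns, and the transposed array undoes this. For $r=2$ this is the usual operation. For general $r$ it is the one used in [7, Lemma 2.1]; see also [4].

Let $P$ be the following transition matrix. Choose $r$ rows independently, each a uniformly random edge in a uniformly random order, and apply the array if it is a switching. Then $P$ is symmetric. The *switch chain* is its lazy version $(I+P)/2$. Its *mixing time* $t_{\rm mix}$ is the first time at which its law is within total variation distance $1/4$ of uniform, for every initial state. The Dirichlet form of $P$ is

$$\mathcal E(f,g):=\frac1{2|\mathcal G|}\sum_{G,G'}P(G,G')(f(G)-f(G'))(g(G)-g(G')).$$

We use the functions

$$\varphi(t):=t\log t-t+1,\qquad \psi(x,y):=(x-y)\log\frac xy,\qquad \delta(x,y):=\frac{(x-y)^2}{x+y},$$

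where $\delta(0,0):=0$. All three are non-negative. Both $\psi$ and $\delta$ are convex and homogeneous, and hence subadditive. We have the elementary inequalities

$$\delta(x,y)\le\psi(x,y),\qquad \delta(x,y)\le2y\varphi(x/y),\qquad x+y\le4\min\{x,y\}+\delta(x,y).\tag{1.2}$$

Suppose that $H$ is contained in some member of $\mathcal G$, and let $k:=m-|H|$. Let $\mathcal G_H:=\{G\in\mathcal G:H\subseteq G\}$, and write $\mathbb E_H$ for the average over $\mathcal G_H$. For $f>0$, let

$$\operatorname{Ent}_H f:=\mathbb E_H[\varphi(f)]-\varphi(\mathbb E_Hf),\qquad \mathcal I_H(f):=k^{-r}\,\mathbb E_H\Big[\sum\psi(f(G),f(G'))\Big].$$

The sum is over all switchings of $G$ with no row in $H$, and $G'$ is the result of the switching. Both quantities are homogeneous in $f$. We omit $H$ when it is empty, so $\mathcal I(f)=2(r!)^r\mathcal E(f,\log f)$.

The next observation lets us use $\delta$ in signed sums.

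**Remark 1.1.** *Let $x,y,x_i,y_i\ge0$ satisfy $x-y=\sum_i\pm(x_i-y_i)$ and $\sum_i\min\{x_i,y_i\}\le K(x+y)$. Then $\delta(x,y)\le(4K+1)\sum_i\delta(x_i,y_i)$.*

Indeed, let $Z:=\sum_i\delta(x_i,y_i)$. Since $\delta(x,y)\le x+y$, we may assume that $Z\le x+y$. By Cauchy–Schwarz and (1.2), $(x-y)^2\le Z\sum_i(x_i+y_i)\le(4K+1)Z(x+y)$.

## 2. Edge probabilities under a change of measure

In this section we show that if $\mathcal I_H(f)$ is small, then weighting $\mathcal G_H$ by $f$ has little effect on edge probabilities. Lemma 2.1 treats the uniform measure. It is a version of [7, Lemmas 2.1 and 2.2] for irregular degrees, based on the switching method of McKay [20]. As in [7], the upper bound is used to prove the lower bound. Lemma 2.2 treats general $f$. The recursion in its proof is modelled on the Kirkwood–Salsburg equations (see [22]).

Fix $H$ and $k$ as above. Give each vertex $v$ a set of $d_v-\deg_H(v)$ *points*, and let $D$ be the largest number of points at a vertex. There are $N:=rk$ points in total. Put $B:=N^{r-1}$.

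A *cell* is a set of $r$ points. It is *forbidden* if two of its points belong to the same vertex, or if its vertices form an edge of $H$. Two non-forbidden cells, possibly equal, are *parallel* if they have the same vertices. Two distinct cells *clash* if they intersect or are parallel. A *packing* is a set of non-forbidden cells, no two of which clash. A cell is *blocked* by a packing $M$ if it is forbidden or parallel to a cell of $M$.

Let $\Omega$ be the set of packings with $k$ cells, and let $\pi$ be the uniform measure on $\Omega$. Each member of $\mathcal G_H$ corresponds to the same number of members of $\Omega$. For a measure $\mu$ on $\Omega$, write $\mu[T]:=\mu(\{M:T\subseteq M\})$.

We say that $H$ is *$\varepsilon$-sparse* if $D\le\varepsilon N$, $D^r\le\varepsilon B$, and every point lies in at most $\varepsilon B$ forbidden cells. This implies $N\ge1/\varepsilon$. **Throughout this section, $H$ is $\varepsilon$-sparse and $\varepsilon$ is sufficiently small in terms of $r$.** Implicit constants do not depend on $\varepsilon$.

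For a packing $M$, an *$M$-array* is an $r\times r$ array of distinct points whose rows are cells of $M$. An array is *proper* if its points belong to distinct vertices. An $M$-array is *bad* if it is improper or has a column blocked by $M$. Otherwise we call it a switching of $M$. For $M\in\Omega$, these correspond exactly to the switchings of the associated $r$-graph with no row in $H$.

Every packing $M$ has the following properties.

- **(S1)** Each cell is parallel to at most $\varepsilon B$ cells. Each point lies in at most $2\varepsilon B$ cells blocked by $M$.
- **(S2)** For each $g\in M$, there are $O(\varepsilon B)$ bad $M$-arrays with $g$ as a row. There are also $O(\varepsilon B)$ $M$-arrays with a column parallel to $g$.

For (S1), note that a vertex is used by at most $D$ cells of $M$, and each of these is parallel to at most $D^{r-1}$ cells through a given point. For (S2), note that any one column determines an $M$-array up to $O(1)$ choices, and that every column meets every row. Together with (S1), this accounts for all but the improper arrays with row $g$. There are $O(DN^{r-2})=O(\varepsilon B)$ of those.

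Fix an ordering of each cell. Let $T$ be a packing with $s$ cells and let $e\in T$. Let $\mathcal S(T,e)$ be the set of triples $(M,A,M')$ such that $T\subseteq M\in\Omega$, the array $A$ is a switching of $M$ with first row $e$ and no other row in $T$, and $M'$ is the result. By transposition, these triples correspond bijectively to the choices of $M'\in\Omega$ containing $T-e$ together with a switching of $M'$ with first column $e$. If bad arrays are included, both sides are easy to count.

- **(C1)** For each $M\in\Omega$ containing $T$, exactly $\alpha:=(r!)^{r-1}\prod_{i=0}^{r-2}(k-s-i)$ $M$-arrays have first row $e$ and no other row in $T$. If $s\le k/2$, then $\alpha=\Theta(B)$.
- **(C2)** For each $M'\in\Omega$ containing $T-e$, exactly $\beta:=((r-1)!)^r$ $M'$-arrays have first column $e$, unless two points of $e$ share a cell of $M'$. In that case there are none.

**Lemma 2.1.** *Let $T$ be a packing and let $e\in T$. If $|T|\le k/2$, then $\pi[T]=O(\pi[T-e]/B)$. If $|T|\le k/4$, then $\pi[T]=\Theta(\pi[T-e]/B)$.*

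*Proof.* By (C1) and (S2), each $M\supseteq T$ lies in $\Theta(B)$ triples of $\mathcal S(T,e)$. By (C2), each $M'\supseteq T-e$ lies in at most $\beta$. This gives the upper bound.

For the lower bound we may assume $\pi[T-e]>0$. Choose $M'\supseteq T-e$ uniformly from $\Omega$. It suffices to show that $M'$ has a switching with first column $e$ with probability at least $1/2$. By the upper bound, any $j\le r+1$ given cells outside $T-e$ all lie in $M'$ with probability $O(B^{-j})$. If there is no such switching, then one of the following occurs.

(a) A cell parallel to $e$ lies in $M'$. There are at most $\varepsilon B$ such cells, and none is in $T-e$.

(b) A cell of $M'$ contains two points of $e$, or two cells of $M'$ meeting $e$ use a common vertex. There are $O(N^{r-2})=O(\varepsilon B)$ such cells and $O(\varepsilon B^2)$ such pairs of cells.

(c) Some proper $M'$-array with first column $e$ has another column blocked by $T-e$. By (S1) there are $O(\varepsilon B^r)$ candidates for this array.

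(d) Some proper $M'$-array with first column $e$ has a column parallel to a cell $g\in M'\setminus(T-e)$. There are $O(\varepsilon B^{r+1})$ candidates for the array and $g$. Since the array is proper, $g$ is not one of its rows.

Each of these events has probability $O(\varepsilon)$, as required. ∎

Now let $f>0$ satisfy $\mathbb E_Hf=1$. Regard $f$ as a function on $\Omega$, and let $\nu:=f\pi$. Write $\delta(T):=\delta(\nu[T],\pi[T])$ and

$$\mathcal D:=\frac1B\sum_{M\in\Omega}\ \sum_{\text{switchings of }M}\psi(\nu(M),\nu(M'))=O(k\,\mathcal I_H(f)).\tag{2.1}$$

**Lemma 2.2.** *Summing over all non-forbidden cells $e$, we have*
$$\sum_e\delta(\{e\})=O\big(\mathcal D+k2^{-k/2}\operatorname{Ent}_Hf\big).$$

*Proof.* Let $T$ be a packing with $s$ cells, where $1\le s\le k/4$, and let $e\in T$. We first bound $\delta(T)$ in terms of other packings.

Let $A$ be an array whose rows lie in a packing $M$. The indicator that $A$ is bad can be written as $\sum_{W\in\mathcal W(A)}\pm\mathbf 1\{W\subseteq M\}$, where $\mathcal W(A)$ and the signs do not depend on $M$. Indeed, if $A$ is improper or has a forbidden column, take $\mathcal W(A):=\{\varnothing\}$. Otherwise use inclusion–exclusion, with $W$ ranging over the non-empty sets of cells parallel to distinct columns of $A$. At most $2^r$ members of $\mathcal W(A)$ are contained in $M$, and none is unless $A$ is bad.

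Let $\mathcal L(T,e)$ list the following sets, with multiplicity, omitting those which are not packings:

1. $T\cup\operatorname{rows}(A)\cup W$, where $A$ has first row $e$ and no other row in $T$, and $W\in\mathcal W(A)$;
2. $(T-e)\cup\operatorname{rows}(A)\cup W$, where $A$ has first column $e$, and $W\in\mathcal W(A)$;
3. $(T-e)\cup V$, where $V$ consists of fewer than $r$ disjoint cells which all meet $e$ and together cover it.

These sets have between $s$ and $s+2r$ cells. Counting $\mathcal S(T,e)$ from both sides by (C1) and (C2), we find that every measure $\mu$ on $\Omega$ satisfies

$$\alpha\mu[T]=\beta\mu[T-e]+\sum_{\mathcal S(T,e)}(\mu(M)-\mu(M'))+\sum_{U\in\mathcal L(T,e)}c_U\,\mu[U],\tag{2.2}$$

where $c_U\in\{1,-1,-\beta\}$ does not depend on $\mu$. For $\mu=\pi$ the first sum vanishes.

Subtract (2.2) for $\pi$ from (2.2) for $\nu$. We have $\sum_{\mathcal S(T,e)}\nu(M)\le\alpha\nu[T]$. Moreover, Lemma 2.1 gives

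$$\pi[T-e]+\sum_{U\in\mathcal L(T,e)}\pi[U]=O(B\pi[T]+\pi[T-e])=O(\alpha\pi[T]).$$

So Remark 1.1 applies with $x=\alpha\nu[T]$, $y=\alpha\pi[T]$ and $K=O(1)$. It yields

$$B\,\delta(T)=O\Big(\delta(T-e)+\sum_{\mathcal S(T,e)}\psi(\nu(M),\nu(M'))+\sum_{U\in\mathcal L(T,e)}\delta(U)\Big).\tag{2.3}$$

We now average this inequality. For a non-negative function $w$ on packings, let

$$\|w\|:=\max_{M,g}\sum_{T:\,g\in T\subseteq M}w(T),$$

where $M$ ranges over all packings and $g$ over the cells of $M$. For $s\ge1$, let $h_s$ be the maximum of $\sum_Tw(T)\delta(T)$ over all $w$ which are supported on packings with $s$ cells and satisfy $\|w\|\le1$. Put $h_0:=0$, and note that $\delta(\varnothing)=0$. The sum in the lemma is $h_1$. Subadditivity and (1.2) give

$$h_s\le k\sum_{M\in\Omega}\delta(\nu(M),\pi(M))\le2k\operatorname{Ent}_Hf.\tag{2.4}$$

We claim that, for some $K=K(r)\ge1$ and all $1\le s\le k/4$,

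$$h_s\le K\Big(h_{s-1}+\mathcal D+\varepsilon\sum_{j=0}^{2r}h_{s+j}\Big).\tag{2.5}$$

Fix $w$ attaining $h_s$, and extend it by zero to all other sets of cells. We will need the following estimate. Let $M$ be a packing, let $g\in M$, and let $\eta\ge\varepsilon$. Let $Q$ be a set of non-forbidden cells with at most $\eta B$ through each point. Then

$$\sum_{\substack{g\in T'\subseteq M\\|T'|=s-1}}\ \sum_{e\in Q}w(T'+e)=O(s\eta B).\tag{2.6}$$

The terms with $e\in M$ contribute at most $s$. For the others, select each cell of $Q$ independently with probability $q:=1/(2(r+1)s\eta B)$. Let $M^*$ consist of those cells, selected or in $M$, which clash with no selected cell. Then $M^*$ is a packing. Each cell clashes with at most $(r+1)\eta B$ members of $Q$, so every packing $T'+e$ in the sum lies in $M^*$ with probability at least $q/2$. These packings are distinct, since $e\notin M$, and they all contain $g$. Their total weight is therefore at most $2/q$. This proves (2.6).

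Multiply (2.3) by $w(T)/(sB)$ and sum over all $T$ and $e\in T$. The left side becomes $h_s$. The first term on the right becomes $\sum_{T'}w^-(T')\delta(T')$, where $w^-(T'):=\sum_{e\notin T'}w(T'+e)/(sB)$. By (2.6) with $\eta=1$ we have $\|w^-\|=O(1)$, so this term is $O(h_{s-1})$. The second term contributes at most $\mathcal D$, because $\sum_{T:e\in T\subseteq M}w(T)\le1$.

The third term becomes $\sum_Uw^+(U)\delta(U)$ for a non-negative function $w^+$. To prove (2.5) it remains to show that $\|w^+\|=O(\varepsilon)$. Fix a packing $M$ and $g\in M$. We must show that the sum of $w(T)$, over all $T$, $e\in T$ and $U\in\mathcal L(T,e)$ with $g\in U\subseteq M$, is $O(s\varepsilon B)$.

Suppose first that $U$ has type 1. Then $T\subseteq M$ and $A$ is a bad $M$-array. By (S2), each pair $(T,e)$ gives $O(\varepsilon B)$ such terms, so those with $g\in T$ contribute $O(s\varepsilon B)$. If $g\notin T$, then $g$ is a row of $A$ or is parallel to a column of $A$. By (S2) there are $O(\varepsilon B)$ such arrays. Each determines $e$ and contributes $O(1)$.

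Now suppose that $U$ has type 2 or 3. Then $T-e\subseteq M$, and each pair $(T,e)$ gives $O(1)$ terms. Let $Q$ be the set of non-forbidden cells which have two points in one cell of $M$ or are columns of bad $M$-arrays. Then $e\in Q$, and by (S2) each point lies in $O(\varepsilon B)$ members of $Q$. By (2.6), the terms with $g\in T-e$ contribute $O(s\varepsilon B)$.

In the remaining terms, either $g$ meets $e$, or $e$ is a column of an $M$-array with a column parallel to $g$. This leaves $O(\varepsilon B)$ choices of $e\in Q$. Each contributes $O(1)$, since all the relevant sets $T$ contain $e$ and lie in one packing. This packing is obtained from $M$ by deleting the cells which clash with $e$ and adding $e$. We have proved (2.5).

Finally, put $z:=1/(4K)$, $s_0:=\lfloor k/4\rfloor$ and $Z:=\sum_{s=1}^{s_0}z^sh_s$. We may assume that $(2r+1)K\varepsilon z^{-2r}\le1/4$. Multiplying (2.5) by $z^s$, summing, and using (2.4) for $s>s_0$ gives

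$$Z\le\tfrac14Z+\mathcal D+\tfrac14\big(Z+z^{s_0}k\operatorname{Ent}_Hf\big).$$

The lemma follows since $h_1\le Z/z$ and $z^{s_0}=O(2^{-k/2})$. ∎

**Corollary 2.3.** *There are $\varepsilon,C_0>0$, depending only on $r$, such that the following holds. Let $H$ be $\varepsilon$-sparse. Choose $G\in\mathcal G_H$ uniformly, and then choose an edge $g\in G\setminus H$ uniformly. For every $f>0$,*

$$\operatorname{Ent}_Hf-\mathbb E[\operatorname{Ent}_{H+g}f]\le C_0\big(\mathcal I_H(f)+2^{-k/2}\operatorname{Ent}_Hf\big).$$

*Proof.* We may assume that $\mathbb E_Hf=1$. For a non-forbidden cell $e$, put $F_e:=\nu[e]/\pi[e]$. By symmetry between the points of a vertex, $F_e$ is the mean of $f$ given that the corresponding edge is present. The left side thus equals $k^{-1}\sum_e\pi[e]\varphi(F_e)$.

Let $K_0$ be a large constant. If $F_e\le K_0$, then $\varphi(t)\le(t-1)^2$ gives $\pi[e]\varphi(F_e)\le(K_0+1)\delta(\{e\})$. These terms are covered by Lemma 2.2.

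Suppose that $F_e>K_0$. Let $X$ and $Y$ be the sums of $\nu(M)$ and of $\nu(M')$ over $\mathcal S(\{e\},e)$. Lemma 2.1 gives $\pi[e]=\Theta(1/B)$, so $X=\Theta(B\nu[e])=\Theta(F_e)$. On the other hand, $Y\le\beta$. Since $K_0$ is large, $F_e\log F_e=O(\psi(X,Y))$. By subadditivity,

$$\pi[e]\varphi(F_e)=O\Big(\frac1B\sum_{\mathcal S(\{e\},e)}\psi(\nu(M),\nu(M'))\Big).$$

These terms sum to $O(\mathcal D)$, and the result follows from (2.1). ∎

## 3. The mixing time of the switch chain

We now apply Corollary 2.3 repeatedly, following the martingale method of Lu and Yau [19]. This method was used for random transpositions in [10, 12]. In our setting the revealed $r$-graph may cease to be sparse. We will see that it is enough for this to have probability at most $1/4$ for each fixed $G$.

### 3.1. The upper bound

We say that $r$ distinct edges $g_1,\dots,g_r$ of $G$ are *linked* if $G$ has an edge $\{v_1,\dots,v_r\}$ with $v_i\in g_i$ for all $i$. Each edge lies in $O(\Delta^r)$ linked sets. The first lemma deals with the last few edges.

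**Lemma 3.1.** *Let $k\ge r^2$ be a multiple of $r$. Let $R\subseteq G$ consist of $k$ disjoint edges, no $r$ of which are linked, and let $H:=G\setminus R$. Then any two members of $\mathcal G_H$ are connected by switchings with no row in $H$.*

*Proof.* Let $H\cup R'\in\mathcal G_H$, where $R'$ is a perfect matching of $V(R)$. Each vertex of $V(R)$ joins the members of $R$ and $R'$ containing it, and this defines an $r$-regular bipartite multigraph. By König's edge-colouring theorem, $V(R)$ has an $r$-colouring in which every edge of $R$ and of $R'$ receives all colours. A monochromatic $r$-set meets $r$ distinct edges of $R$, so it is not in $H$.

Split $R'$ into groups of $r$ edges, order each edge by colour, and switch each group. All the resulting edges are monochromatic. We can do the same with $R$.

It remains to connect any two perfect matchings of one colour class. Each has at least $r$ edges. Two vertices in different edges can be exchanged by placing them in the same column, switching, exchanging their positions within the new edge, and switching back. Such exchanges connect all perfect matchings of the class. ∎

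Fix $\varepsilon$ and $C_0$ as in Corollary 2.3. Choose a sufficiently large multiple $k_0$ of $r$, and then a sufficiently small $c>0$. In particular, $C_0\sum_{k>k_0}2^{-k/2}\le1/4$, and $\Delta^r\le cm^{r-1}$ implies $m>k_0$.

Let $|H|=m-k$. If $k>k_0$, call $H$ *good* if it is $\varepsilon$-sparse. If $k=k_0$, call $H$ good if $\mathcal G_H$ is connected by switchings with no row in $H$.

**Lemma 3.2.** *Suppose that $\Delta^r\le cm^{r-1}$, and fix $G\in\mathcal G$. Order its edges uniformly at random, and let $H_k$ consist of the first $m-k$ edges. With probability at least $3/4$, all of $H_m,\dots,H_{k_0}$ are good.*

*Proof.* The set $R:=G\setminus H_k$ is a uniformly random set of $k$ edges. By Lemma 3.1, $H_{k_0}$ fails to be good with probability $O(k_0^2\Delta/m+k_0^r\Delta^r/m^{r-1})$. This is at most $1/8$ for small $c$.

Let $k>k_0$. We use the notation of Section 2 for $H_k$, and identify the points with the incidences between vertices and edges of $R$. Put $j:=\lfloor(\varepsilon B)^{1/r}\rfloor$. Note that $\Delta k/m\le c^{1/r}k^{1-1/r}$. So the probability that some edge of $R$ meets at least $j$ others is at most

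$$k\binom{r\Delta}{j}\Big(\frac km\Big)^j\le k\Big(\frac{3r\Delta k}{mj}\Big)^j\le k2^{-j}.$$

If this does not happen, then $D^r\le\varepsilon B$. Since $k$ is large, it follows that $D\le\varepsilon N$. It also follows that each point lies in $O(DN^{r-2})\le\varepsilon B/2$ cells with a repeated vertex.

Condition on a given edge $g$ lying in $R$, and let $Y$ count the linked sets in $R$ containing $g$. Each point of $g$ lies in $O(Y+N^{r-2})$ cells whose vertices form an edge of $H_k$. We have $\mathbb EY=O(ck^{r-1})$, and replacing one edge of $R$ changes $Y$ by $O(k^{r-2})$. Expose the other edges of $R$ one at a time. By Azuma's inequality, the number of these cells exceeds $\varepsilon B/2$ with probability at most $\exp(-c'\varepsilon^2k)$, where $c'=c'(r)>0$.

Hence $H_k$ fails to be good with probability at most $k2^{-j}+k\exp(-c'\varepsilon^2k)$. The sum over $k>k_0$ is at most $1/8$. ∎

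We use the following standard facts about a finite reversible chain (see [2]). If it is irreducible, then $\operatorname{Ent}f\le\Gamma\mathcal E(f,\log f)$ holds for some $\Gamma$ and all $f>0$. This inequality implies $\operatorname{Var}g\le2\Gamma\mathcal E(g,g)$. It also implies that, in continuous time, relative entropy decreases by a factor of at least $e^{t/\Gamma}$ in time $t$.

We also use [18, Theorem 20.3]. If $t$ is a sufficiently large integer and the continuous-time chain is at distance less than $1/8$ from stationarity at time $t$, then the lazy chain is within distance $1/4$ after $4t$ steps.

**Theorem 3.3.** *For every $r\ge2$ there are $c,C>0$ such that the following holds. If $\Delta^r\le cm^{r-1}$, then all $f\colon\mathcal G\to(0,\infty)$ and $g\colon\mathcal G\to\mathbb R$ satisfy*

$$\operatorname{Ent}f\le Cm\,\mathcal E(f,\log f),\qquad \operatorname{Var}g\le Cm\,\mathcal E(g,g).$$

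*Moreover, $t_{\rm mix}\le Cm\log m$.*

*Proof.* Assume that $\mathbb Ef=1$. Choose $G\in\mathcal G$ uniformly, and define $H_k$ as in Lemma 3.2. Given $H_m,\dots,H_k$, the $r$-graph $G$ is uniform in $\mathcal G_{H_k}$. We have

$$\mathbb E[\operatorname{Ent}_{H_k}f]\le\operatorname{Ent}f,\qquad \mathbb E[\mathcal I_{H_k}(f)]=\frac{m^r\binom kr}{k^r\binom mr}\,\mathcal I(f)\le\mathcal I(f).\tag{3.1}$$

Let $\mathcal B$ be the event that some $H_k$ with $k\ge k_0$ is not good. Let $\kappa$ be the largest such $k$, and put $\kappa:=k_0$ if there is none. For $k>k_0$, the event $\{\kappa<k\}$ is determined by $H_m,\dots,H_k$ and implies that $H_k$ is $\varepsilon$-sparse. By Corollary 2.3 and (3.1),

$$\operatorname{Ent}f-\mathbb E[\operatorname{Ent}_{H_\kappa}f]=\sum_{k>k_0}\mathbb E\big[\mathbf 1_{\kappa<k}(\operatorname{Ent}_{H_k}f-\operatorname{Ent}_{H_{k-1}}f)\big]\le C_0m\,\mathcal I(f)+\tfrac14\operatorname{Ent}f.$$

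Outside $\mathcal B$, the switchings on $\mathcal G_{H_\kappa}$ define one of a bounded number of irreducible chains, up to isomorphism. By (3.1), it follows that $\mathbb E[\mathbf 1_{\mathcal B^c}\operatorname{Ent}_{H_\kappa}f]=O(\mathcal I(f))$.

On $\mathcal B$ we use $\operatorname{Ent}_Hf\le\mathbb E_H[\varphi(f)]$. Since $\varphi\ge0$ and Lemma 3.2 holds for every $G$,

$$\mathbb E[\mathbf 1_{\mathcal B}\operatorname{Ent}_{H_\kappa}f]\le\mathbb E[\mathbf 1_{\mathcal B}\,\varphi(f(G))]\le\tfrac14\mathbb E[\varphi(f(G))]=\tfrac14\operatorname{Ent}f.$$

Altogether, $\operatorname{Ent}f=O(m\,\mathcal I(f))$. This gives both inequalities, and in particular the chain is irreducible.

The initial relative entropy is $\log|\mathcal G|\le\log((rm)!)=O(m\log m)$. By Pinsker's inequality, the continuous-time chain is at distance less than $1/8$ from uniform at time $O(m\log m)$. The bound on $t_{\rm mix}$ follows. ∎

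### 3.2. A lower bound

The usual coupon collector argument gives a matching bound.

**Proposition 3.4.** *Fix $0<\gamma<1$. If $\Delta^r\le m^{r-1-\gamma}$ and $m$ is sufficiently large, then $t_{\rm mix}\ge\gamma m\log m/(4r)$.*

*Proof.* Fix an initial state $G_0$. The empty $r$-graph is $\varepsilon$-sparse, so by Lemma 2.1 a uniform member of $\mathcal G$ shares $O(m\Delta^r/m^{r-1})=O(m^{1-\gamma})$ edges with $G_0$ on average. With probability $1-o(1)$ it shares fewer than $m^{1-\gamma/2}$.

Store the edges in $m$ positions, with new edges taking the positions of those they replace. In $t\le\gamma m\log m/(4r)$ steps the chain selects at most $rt$ independent uniform positions. By Chebyshev's inequality, with probability $1-o(1)$ more than $m^{1-\gamma/2}$ positions are never selected. These still hold edges of $G_0$. ∎

## 4. The Steger–Wormald algorithm

From now on $r=2$, and $\mathcal G$ is the set of $d$-regular graphs on $n$ vertices. By Theorem 3.3, it suffices to show that a typical switching changes the probability of producing a graph by a relative amount $o((nd)^{-1/2})$. Applying switchings to the runs of a process is an idea of Molloy, Surya and Warnke [21]. Here we integrate over the arrival times of both switched edges, which makes the first-order terms cancel.

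Put
$$p:=d/n,\qquad \ell:=\log n,\qquad L:=\lceil\ell^3\rceil,\qquad N_0:=nd,\qquad N_1:=2L^3.$$
We assume that $n$ is large and $p\le\ell^{-4}$. The notation $\tilde O$ hides an absolute power of $\ell$.

### 4.1. Typical runs

A *run* is a single attempt of the algorithm. It is at *level* $N$ when $N$ points are unused, so all levels are even. Let $\rho_v$ be the number of unused points at $v$, and let $\bar\rho:=N/n$. Let $b_v$ be the sum of $\rho_u$ over $v$ and its current neighbours.

A pair of unused points is *suitable* if the algorithm may choose it. There are $S=\frac12\sum_v\rho_v(N-b_v)$ suitable pairs. Let $X_N$ be the number of unsuitable pairs of unused points at level $N$. We run the process in continuous time, choosing each suitable pair at rate $1$.

**Lemma 4.1.** *There is an event $\mathcal T$ of probability $1-O(n^{-10})$ on which the run reaches level $N_1$ and the following hold up to that time, for all vertices $u,v$.*

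*(i) If $\bar\rho\ge L$, then $|\rho_v-\bar\rho|\le\ell\bar\rho^{1/2}$. Otherwise $\rho_v\le3L$.*

*(ii) $b_v=O(pN+L^2)$ and $|b_u-b_v|=\tilde O(p\sqrt{nN}+1)$.*

*(iii) The time spent at each level $N>N_1$ is at most $\ell^2/N^2$, and $\int_0^tN(\tau)\,\mathrm d\tau=\log(N_0/N(t))+O(1)$.*

*Moreover, $\mathbb E[\mathbf 1_{\mathcal T}X_N]=O(pN^2)$ for all $N\ge N_1$.*

*Proof.* First consider the levels with $\bar\rho\ge L$. Put $Y_v:=\rho_v/\bar\rho-1$ and $\xi(N):=\ell\sqrt{n/N}$, and stop when some $|Y_v|$ exceeds $\xi$. Before this time,
$$b_v=(1+d-\bar\rho)\bar\rho+O(pN\xi).$$
This gives (ii) at these levels. It also shows that the next edge contains $v$ with probability
$$\rho_v(N-b_v)/S=(2\rho_v/N)(1+O(p\xi)).$$

So a step changes $Y_v$ by $O(n/N)$, with conditional mean $O(p\xi/N)$ and conditional variance $O(n/N^2)$. Down to level $N$, the means sum to $O(p\xi(N))$ and the variances sum to $O(n/N)$. By Freedman's inequality [8], the probability that $v$ causes a stop at level $N$ is $\exp(-\Omega(\ell^2))$. A union bound gives the first part of (i). The second part follows since $\rho_v$ never increases.

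Now run the process down to level $N_1$, stopping if (i) fails or some $b_v$ exceeds $C_1(pN+L^2)$, where $C_1$ is a large constant. Before stopping, the next pair meets a given set of $j\le L$ unused points with probability at least
$$\frac{2j}N\Big(1-\frac{\max_vb_v+j}N\Big).$$
Note that $\sum_{N\ge N_1}(pN+L^2)/N^2=o(1)$, where the sum is over levels. Hence, conditional on the history up to level $N'\ge N$,

$$\mathbb P[\text{level }N\text{ is reached with these }j\text{ points unused}]\le(2N/N')^j.\tag{4.1}$$

Let $N_2$ be the first level with $\bar\rho<L$. At that level, $b_v$ counts $O(pN_2)$ points. Let $Y$ be the number of these which are unused at a later level $N$, with $Y:=0$ if we stop before then. By (4.1), the $L$-th factorial moment of $Y$ is at most $(C_2pN)^L$ for an absolute constant $C_2$. So $Y\le2C_2pN+L$ with probability at least $1-2^{-L}$.

After level $N_2$, the vertex $v$ gains at most $3L$ neighbours, which add at most $9L^2$ to $b_v$. Thus, for large $C_1$, the process stops with probability $O(n^{-10})$. This proves (ii), since $pN\le p\sqrt{LnN}$ when $\bar\rho<L$. As $b_v<N$ throughout, the run reaches level $N_1$.

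Given the sequence of chosen pairs, the holding times are independent exponential variables with rates $S=(N^2/2)(1+O(p+L^2/N))$. This gives the first part of (iii). The integral up to level $N$ is a sum of independent exponential variables. Their means are $O(1/N_1)$ and sum to $\log(N_0/N)+o(1)$, and their variances sum to $O(1/N_1)$. Bernstein's inequality gives the second part.

Finally, we estimate $X_N$ using (4.1). Pairs within one vertex contribute $O(nd^2(N/N_0)^2)=O(N^2/n)$ to the expectation. Any other unsuitable pair lies in two vertices which were joined, through two further points, at some level $N'>N$. There are at most $(nd^2)^2$ choices for the four points and at most $N_0$ for $N'$. Each choice has probability
$$O\big((N'/N_0)^4\cdot N'^{-2}\cdot(N/N')^2\big)=O(N^2/N_0^4).$$
The total is $O(pN^2)$. ∎

If $X_{N_1}=0$, then the remaining points lie in distinct, pairwise non-adjacent vertices, and the run succeeds. So Lemma 4.1 implies that

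$$\mathbb P[\text{the run gets stuck}]=\tilde O(p).\tag{4.2}$$

### 4.2. The effect of a switching

In every successful run, the product of the rates $\rho_u\rho_v$ of the chosen edges is $(d!)^n$. Hence the density of producing $G$ with given arrival times is

$$(d!)^n\exp\Big(-\int_0^\infty S(\tau)\,\mathrm d\tau\Big).\tag{4.3}$$

Consider a switching from $G=J+ab+xy$ to $G'=J+ax+by$, and fix the arrival times of the edges of $J$. Let $J_\tau$ be the part of $J$ present at time $\tau$. Let $\hat\rho_v(\tau)$ be the degree of $v$ in $J\setminus J_\tau$, and let $\sigma_v(\tau)$ be the sum of $\hat\rho_u(\tau)$ over all $u\ne v$ with $uv\notin J_\tau$.

Suppose that $ab$ and $xy$ arrive at times $s$ and $t$. Then $S$ is obtained from $\frac12\sum_v\hat\rho_v\sigma_v$ by three corrections:

- Add $\sigma_a+\sigma_b+1$ before time $s$, and subtract $\hat\rho_a\hat\rho_b$ afterwards.
- Do the same for $xy$ and $t$.
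- Before time $\min\{s,t\}$, add $\chi(\tau):=2+\mathbf 1\{ay\notin J_\tau\}+\mathbf 1\{bx\notin J_\tau\}$.

The analogous description holds for $G'$, with the same $\chi$. Define

$$w_{uv}(s):=\exp\Big(-\int_0^s(\sigma_u+\sigma_v+1)\,\mathrm d\tau+\int_s^\infty\hat\rho_u\hat\rho_v\,\mathrm d\tau\Big),$$

$$I:=\int_0^\infty\!\!\int_0^\infty w_{ab}(s)\,w_{xy}(t)\exp\Big(-\int_0^{\min\{s,t\}}\chi\,\mathrm d\tau\Big)\mathrm ds\,\mathrm dt.$$

Define $I'$ in the same way using $w_{ax}$ and $w_{by}$. Let $\mu(G)$ be the probability that a run produces $G$. By (4.3),

$$\mu(G)=\int WI,\qquad\mu(G')=\int WI',\tag{4.4}$$

where the integrals are over the arrival times of $J$, and $W\ge0$ is the same function in both.

A successful run, together with a switching of its output, determines $I$ and $I'$. For such a run, let $\tau_1$ be the time at which it reaches level $N_1$, and let $\tau_2$ be the first time at which $\bar\rho<L$. Put

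$$\eta_{uv}:=\min\Big\{1,\int_{\tau_2}^\infty\hat\rho_u\hat\rho_v\,\mathrm d\tau\Big\}.$$

**Lemma 4.2.** *For every successful run in $\mathcal T$ and every switching of its output,*
$$\min\{1,|I'/I-1|\}=\tilde O(1/n+\eta_{ab}+\eta_{xy}+\eta_{ax}+\eta_{by}).$$

*Proof.* We may assume that all four values $\eta_{uv}$ are less than $1$. The quantities $N$, $\bar\rho$, $\rho_v$ and $b_v$ refer to the given run. We have $\hat\rho_v=\rho_v+O(1)$ and $\sigma_v=N-b_v+O(\bar\rho+L)$. So, up to time $\tau_1$, the bounds of Lemma 4.1(ii) also hold with $N-\sigma_v$ in place of $b_v$.

For $s\le\tau_1$, define

$$w(s):=\exp\Big(-2\int_0^s\sigma_a\,\mathrm d\tau+\int_{[s,\tau_2]}\bar\rho^2\,\mathrm d\tau\Big),$$

$$\theta_v(s):=\int_0^s(\sigma_a-\sigma_v)\,\mathrm d\tau+\int_{[s,\tau_2]}\bar\rho(\hat\rho_v-\bar\rho)\,\mathrm d\tau,$$

where $[s,\tau_2]$ is empty if $s>\tau_2$. We estimate these integrals level by level using Lemma 4.1. With $N=N(s)$, this gives

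$$w(s)=\Theta(N^2/N_0^2),\qquad s=O(\ell^2/N),\qquad|\theta_v(s)|=\tilde O\big(p\sqrt{n/N}+1/N\big).\tag{4.5}$$

Here the second integral in $\theta_v$ is $O(\ell^3\bar\rho^{1/2}/n)$, and we used that $\bar\rho^{1/2}/n\le p\sqrt{n/N}$. The first bound in Lemma 4.1(ii) also gives $|\theta_v|=O(p\ell^3+\ell^2L^2/N_1)=o(1)$. Furthermore,
$$\int_0^{\tau_2}|(\hat\rho_u-\bar\rho)(\hat\rho_v-\bar\rho)|\,\mathrm d\tau=\tilde O(1/n).$$
Therefore, for each of the four pairs $uv$ and all $s\le\tau_1$,

$$w_{uv}(s)=w(s)\exp\big(\theta_u(s)+\theta_v(s)-s+O(\eta_{uv})+\tilde O(1/n)\big),\tag{4.6}$$

and the exponent is $O(1)$.

Let $Z:=\int_0^{\tau_1}w(s)\,\mathrm ds$, and write $\langle\cdot\rangle$ for the average on $[0,\tau_1]$ with density $w/Z$. We have $w(s)\ge e^{-2N_0s}$, and $\tau_1\ge1/N_0$ by Lemma 4.1(iii). So $1/Z=O(N_0)$, and each level has mass $\tilde O(1/N_0)$ under this average. By (4.5),

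$$\langle s\rangle=\tilde O(1/n),\qquad\langle\theta_v^2\rangle=\tilde O\Big(\frac1{N_0}\sum_N\Big(\frac{p^2n}N+\frac1{N^2}\Big)\Big)=\tilde O(1/n).\tag{4.7}$$

For $s>\tau_1$ we have $w_{uv}(s)\le w_{uv}(\tau_1)e^{-(s-\tau_1)}$. These times contribute $O(N_1^2/N_0^2)=\tilde O(Z/n)$ to $\int w_{uv}$. Expanding (4.6) now gives

$$\int_0^\infty w_{uv}(s)\,\mathrm ds=Z\big(1+\langle\theta_u\rangle+\langle\theta_v\rangle+O(\eta_{uv})+\tilde O(1/n)\big).$$

By (4.6), this integral is also $\Theta(Z)$.

The factor involving $\chi$ differs from $1$ by at most $\min\{1,4s\}$. By (4.7) and the bound for $s>\tau_1$, omitting it changes $I$ and $I'$ by $\tilde O(Z^2/n)$. Also, $\langle\theta_u\rangle\langle\theta_v\rangle=\tilde O(1/n)$ by (4.7). Hence $I/Z^2$ and $I'/Z^2$ are both $\Theta(1)$, and both equal
$$1+\langle\theta_a\rangle+\langle\theta_b\rangle+\langle\theta_x\rangle+\langle\theta_y\rangle$$
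up to the stated error. ∎

**Theorem 4.3.** *There is an absolute constant $K$ such that the following holds for all sufficiently large $n$ and all $1\le d<n$ with $nd$ even. A run of the Steger–Wormald algorithm gets stuck with probability at most $(d/n)\log^Kn$. The output of the algorithm is within total variation distance $(d/n)^{1/2}\log^Kn$ of the uniform distribution on $d$-regular graphs.*

*Proof.* Both bounds are trivial if $p>\ell^{-4}$ and $K\ge4$. So assume that $p\le\ell^{-4}$. The first bound is then (4.2).

Let $g(G):=(|\mathcal G|\mu(G))^{1/2}$. By (4.4) and Cauchy–Schwarz,
$$\big(\sqrt{\mu(G)}-\sqrt{\mu(G')}\big)^2\le\int W\big(\sqrt I-\sqrt{I'}\big)^2.$$
If $I\ge I'$, then $(\sqrt I-\sqrt{I'})^2\le I\min\{1,|I'/I-1|\}^2$. Reversing the switching exchanges $I$ and $I'$. Summing over all $G$ and all switchings therefore gives

$$\mathcal E(g,g)\le\frac1{(2m)^2}\,\mathbb E\Big[\sum\min\{1,|I'/I-1|\}^2\Big].\tag{4.8}$$

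The expectation is over a run, and the sum is over the switchings of its output. The sum is empty if the run gets stuck. Runs outside $\mathcal T$ contribute $O(n^{-10})$ to (4.8).

Consider a successful run in $\mathcal T$ and one of the four pairs $uv$. Let $N_{uv}$ be the smallest level $N\ge N_1$ at which $\hat\rho_u\hat\rho_v>0$, and put $N_{uv}:=\infty$ if there is none. Then $\eta_{uv}=\tilde O(1/N_{uv})$. This is trivial if $N_{uv}=N_1$, and follows from Lemma 4.1(i) and (iii) otherwise. Hence

$$\eta_{uv}^2=\tilde O\Big(n^{-2}+\sum_{N_1\le N\le N_0}N^{-3}\,\mathbf 1\{N_{uv}\le N\}\Big).\tag{4.9}$$

At most $N$ vertices have unused points at level $N$. So at most $(Nd)^2=(2m)^2N^2/n^2$ switchings have $N_{ax}\le N$. The same holds for $by$.

Suppose that $N_{ab}\le N$. If $ab$ is present at level $N$, then it accounts for an unsuitable pair between $a$ and $b$. Otherwise $ab$ is one of the $\rho_a\ge2$ missing edges at $a$, and $\rho_a\le2\binom{\rho_a}2$. So there are at most $2X_N$ such edges $ab$. By Lemma 4.1, the expected number of such switchings on $\mathcal T$ is $O(mpN^2)=O(m^2N^2/n^2)$. The same holds for $xy$.

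Combining these counts with Lemma 4.2, (4.8) and (4.9) gives $\mathcal E(g,g)=\tilde O(n^{-2})$. By Theor
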